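\documentclass[12pt, oneside, notitlepage]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\con}{\overline}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\title[Eigenfunctions on anti-de Sitter manifolds]{Smooth eigenfunctions of the Laplacian on closed anti-de Sitter $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

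\begin{document}

\begin{abstract}
Kassel and Kobayashi asked whether smooth eigenfunctions are dense in the $L^2$-eigenspaces of a pseudo-Riemannian locally symmetric space. We show that the answer is negative, already for closed anti-de Sitter $3$-manifolds $M$. The negative eigenvalues of the Laplacian of $M$ are exactly the numbers $k(1-k)$, $k \geq 2$, and all have infinite multiplicity. When the holonomy is non-elementary, the smooth functions form a finite-dimensional subspace of each of these eigenspaces. This subspace is zero if and only if a certain equivariant harmonic map is not holomorphic. The proof rests on propagation over polynomially long times along magnetic flows close to the critical energy.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the regularity of Laplace eigenfunctions on closed Lorentzian $3$-manifolds of constant negative curvature. The Laplacian is then a wave operator, and its $L^2$-eigenfunctions need not be smooth. Kassel and Kobayashi asked whether, on a pseudo-Riemannian locally symmetric space, they can at least be approximated by smooth eigenfunctions \cite[Questions 1.1(b)]{KK25}. Our main result, Theorem \ref{theorem:smooth}, answers this question in the negative.

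\subsection{Setting}

Let $\D$ be the unit disc with its metric of curvature $-1$, and let $G \simeq \mathrm{PSL}(2,\R)$ be its group of holomorphic automorphisms. The Killing form makes $G$ a Lorentzian manifold of constant negative curvature, the anti-de Sitter space. Its Laplacian $\Box$ is the Casimir operator. We normalize $\Box$ so that it restricts to the non-negative Laplacian on functions of $\D = G/K$, where $K$ is the stabilizer of $0$. (The sign is opposite to that of \cite{KK25}.)

Let $\Sigma = \Gamma\backslash\D$ be a closed hyperbolic surface, with $\Gamma \subset G$, and let $\rho : \Gamma \to G$ be a representation. A map $f : \D \to \D$ is \emph{equivariant} if $f \circ \gamma = \rho(\gamma) \circ f$ for all $\gamma \in \Gamma$. We assume throughout that $\rho$ is \emph{admissible}, meaning that some equivariant map is $\kappa$-Lipschitz with $0 < \kappa < 1$. The action
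\[
\gamma \cdot g := \gamma g \rho(\gamma)^{-1}
\]
of $\Gamma$ on $G$ is then free, properly discontinuous and cocompact \cite{Sal00,GK17}. We denote the quotient by $M$. Up to finite coverings, all closed anti-de Sitter $3$-manifolds arise in this way \cite{KR85,Kli96,Kas09}, and our statements refer to these models. The manifold $M$ is called \emph{standard} if $\rho(\Gamma)$ fixes a point of $\D$. The representation $\rho$ is \emph{non-elementary} if $\rho(\Gamma)$ has no finite orbit in $\con{\D}$.

We identify functions on $M$ with $\Gamma$-invariant functions on $G$. An eigenfunction is a non-zero $u \in L^2(M)$ such that $\Box u = \lambda u$ in the sense of distributions. For an integer $k \geq 2$, set
\[
\mc{E}_k := \{u \in L^2(M) ~|~ \Box u = k(1-k)u\}.
\]
Since $\Box$ generates the algebra of bi-invariant differential operators on $G$, these are joint eigenspaces in the sense of \cite{KK25}. When $M$ is standard, real-analytic functions are dense in every eigenspace \cite[Theorem 1.12]{KK25}.

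\subsection{Main results}

We begin with a description of the negative eigenvalues.

\begin{theorem}[The negative eigenvalues]
\label{theorem:spectrum}
Let $\rho$ be admissible.
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{\textbf{Landau levels.}} The negative eigenvalues of $\Box$ on $L^2(M)$ are exactly the numbers $k(1-k)$, where $k \geq 2$ is an integer. Each $\mc{E}_k$ has infinite dimension.
\item \emph{\textbf{Low regularity.}} If $r \geq 0$ is an integer and $\kappa r < k(1-\kappa)-1$, then $\mc{E}_k \cap C^r(M)$ is dense in $\mc{E}_k$.
\end{enumerate}
\end{theorem}

Suppose now that $\rho$ is non-elementary. There is then a unique equivariant harmonic map $h : \D \to \D$, see \cite{Don87,Cor88}. Let $\sigma(z)$ be the smallest singular value of $dh(z)$ for the hyperbolic metrics. It descends to a continuous function on $\Sigma$, and we put
\[
\chi := \dfrac{1}{\vol(\Sigma)} \int_\Sigma \sigma^2 ~\dd\!\vol.
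\]
We will see in Lemma \ref{lemma:drift} that $0 < \chi \leq \kappa$.

\begin{theorem}[Smooth eigenfunctions are not dense]
\label{theorem:smooth}
Let $\rho$ be admissible and non-elementary. Let $k \geq 2$ and $r \geq 4k/\chi+1$ be integers.
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{\textbf{Non-holomorphic case.}} If $h$ is not holomorphic, then $\mc{E}_k \cap C^r(M) = \{0\}$.
\item \emph{\textbf{Holomorphic case.}} If $h$ is holomorphic, then $\mc{E}_k \cap C^r(M)$ has finite dimension, and it contains a non-zero real-analytic function.
\end{enumerate}
In both cases, $\mc{E}_k \cap C^\infty(M)$ is not dense in $\mc{E}_k$.
\end{theorem}

Taken together, the two theorems show that the largest $r$ for which $\mc{E}_k \cap C^r(M)$ is dense in $\mc{E}_k$ lies between two positive multiples of $k$, for $k$ large.

The hypothesis of item (i) often holds for topological reasons. The Euler number of $\rho$ is the integer $e(\rho) := (2\pi)^{-1}\int_\Sigma f^*\!\vol$, where $f$ is any smooth equivariant map. It is positive if there is a non-constant holomorphic equivariant map.

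\begin{corollary}[Deformations of a standard manifold]
\label{corollary:deformation}
If $\rho$ is admissible and non-elementary, and $e(\rho) \leq 0$, then no eigenfunction of $\Box$ with negative eigenvalue is smooth. For every $\Sigma$, there are such representations arbitrarily close to the trivial one.
\end{corollary}

Thus a small deformation of $\Gamma\backslash G$ leaves the negative eigenvalues and their multiplicities unchanged, but can destroy all the corresponding smooth eigenfunctions. We make no claim about eigenvalues $\lambda \geq 0$. For elementary $\rho$, we prove nothing beyond Theorem \ref{theorem:spectrum}.

The proof of Theorem \ref{theorem:smooth} has parallels with an argument of Charles and Lefeuvre \cite[Theorem 1.2]{CL25}, and uses unique ergodicity as they do. They obtain a polynomial rate of Quantum Unique Ergodicity for the magnetic Laplacians $\Delta_m$ of a hyperbolic surface at the critical energy $E_c$. Their argument has two parts. Near $E_c$ the magnetic flow is almost unipotent, so smooth observables can be followed for a time which is a power of the frequency. The long-time averages are then controlled by the unique ergodicity of the horocyclic flow. This regime is the relevant one here: on functions of weight $m$ under $K$ one has
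\[
\Box = 2m^2(m^{-2}\Delta_m - E_c), \qquad E_c = \tfrac{1}{2},
\]
so the high frequencies of a fixed eigenfunction of $\Box$ sit at the critical energy.

We attach to $u \in \mc{E}_k$ a family $\Phi_u(z,w)\dd w^k$ of holomorphic differentials on $\D$, indexed by $z \in \D$. Its $m$-th Taylor coefficient in $w$ is an oscillatory integral over a closed magnetic orbit of length about $m$, whose energy is $\mc{O}(m^{-2})$ away from the critical one. Propagating for a time $m^{1/2}$, we show that $\Phi_u(z,\bullet)$ is regular up to $\partial\D$ when $u$ is regular. Next, unique ergodicity shows that $h$ drifts to infinity at speed at least $\chi$. These two facts force all but finitely many Rankin--Cohen brackets of $\Phi_u$ to vanish. It follows that $\Phi_u(z,w) \dd w^k$ is rational with a single pole, and the position of this pole yields a holomorphic equivariant map. All computations take place on the group, and no pseudodifferential calculus is needed.

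\subsection{Literature}

The spectral theory of pseudo-Riemannian locally symmetric spaces was initiated by Kassel and Kobayashi \cite{KK16}, see also the survey \cite{Kob16}. Using generalized Poincar\'e series, they proved that $k(1-k)$ is an eigenvalue of $M$ for all $k$ larger than a constant depending on $M$ \cite[Theorem 1.1]{KK16}. The series of \S\ref{section:construction} are theirs, and so is the observation that they become more regular as $k$ grows. Kannaka \cite{Kan21} showed that the multiplicities are unbounded as $k \to \infty$. Theorem \ref{theorem:spectrum} adds that all $k \geq 2$ occur, that the multiplicities are infinite, and that the series account for all eigenfunctions with negative eigenvalue.

The density of analytic eigenfunctions was proved in \cite[Theorems 1.7 and 1.12]{KK25} for large classes of standard quotients. Compact standard quotients are studied further by Mehdi and Olbrich \cite{MO26}. We know of no earlier quotient for which smooth eigenfunctions were shown not to be dense.

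The closest precedent for Theorem \ref{theorem:smooth} comes from CR geometry. The quotient $\Gamma\backslash(\D\times\D)$ is a disc bundle with Levi-flat boundary, and Diederich and Ohsawa \cite{DO85} studied its pseudoconvexity by means of the harmonic map $h$. Ohsawa and Sibony \cite{OS00} proved that high powers of a positive line bundle on a compact Levi-flat manifold have many CR sections of any given finite regularity. Adachi \cite{Ada14} showed, by a Hartogs-type extension theorem on such disc bundles, that this can fail in regularity $C^\infty$. Proposition \ref{proposition:rigidity} is a statement of the same kind. Its proof is different, and uses the Cohen--Kuznetsov generating series \cite{Coh75,Zag94}.

Finally, the positivity of the drift in Lemma \ref{lemma:drift} is a variant of Furstenberg's theorem on Lyapunov exponents \cite{Fur63}. The averaging over closed magnetic orbits in \S\ref{ssection:averaging} resembles the use of Weinstein's method \cite{Wei77} in \cite[\S4]{CL25}.

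\subsection{Organization of the paper} The dynamical input and the facts we need on the discrete series are gathered in \S\ref{section:background}. Eigenfunctions are constructed in \S\ref{section:construction}. In \S\ref{section:differentials}, we determine the form of $\Phi_u$ for regular $u$. Theorems \ref{theorem:spectrum} and \ref{theorem:smooth} and Corollary \ref{corollary:deformation} are deduced in \S\ref{section:proofs}.

\section{Background}
\label{section:background}

This section has three parts:
\begin{itemize}
\item in \S\ref{ssection:group}, we fix notation and estimate a convolution integral on $G$;
\item in \S\ref{ssection:magnetic}, we prove a propagation estimate and a drift estimate for magnetic flows near the critical energy;
\item in \S\ref{ssection:discrete}, we recall the eigenfunctions of $\Box$ on $G$.
\end{itemize}

\subsection{Geometry of the group}
\label{ssection:group}

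Let $R_\theta \in K$ be the rotation $w \mapsto e^{i\theta}w$, and let $a_t \in G$ be the translation along the real diameter with $a_t(0) = \tanh(t/2)$. Through the Cayley transform, $a_t = \exp(tX)$ and $R_\theta = \exp(\theta V)$, where
\[
X = \tfrac{1}{2}\begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix}, \qquad V = \tfrac{1}{2}\begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix}, \qquad X_\perp := [V,X].
\]
Viewing these matrices as left-invariant vector fields, $\Box = -X^2-X_\perp^2+V^2$.

Write $d$ for the hyperbolic distance and $|g| := d(0,g0)$. Then $g \in K a_{|g|} K$, and $\Ad(g)$ has norm $e^{|g|}$ on $\mathfrak{sl}(2,\R)$. In the coordinates $R_\theta a_t R_{\theta'}$, the Haar measure is a multiple of $\sinh t~\dd t\dd\theta\dd\theta'$. The discreteness of $\Gamma$ and the admissibility of $\rho$ give
\begin{equation}
\label{equation:gamma}
\sharp\{\gamma \in \Gamma ~|~ |\gamma| \leq T\} \leq Ce^T, \qquad |\rho(\gamma)| \leq \kappa|\gamma| + C.
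\end{equation}
For $\nu > 1$, set $\varphi_\nu(g) := \cosh(|g|/2)^{-2\nu}$. This function is comparable to $e^{-\nu|g|}$.

\begin{lemma}
\label{lemma:convolution}
Let $0 < \eps < \nu-1$. There exists $C > 0$ such that for all $g_1,g_2 \in G$:
\[
I(g_1,g_2) := \int_G \varphi_\nu(g)\varphi_\nu(g_1gg_2^{-1}) ~\dd g \leq C e^{-|g_1|}e^{-\eps(|g_1|-|g_2|)}.
\]
\end{lemma}

\begin{proof}
As $\varphi_\nu$ is bi-$K$-invariant, $I(g_1,g_2)$ depends on $g_1$ only through $|g_1|$. Moreover $\varphi_\nu(a_tg)$ and $\varphi_\nu(g)$ are comparable for $|t| \leq 1$. Hence $I(x,g_2) \geq C^{-1}I(g_1,g_2)$ for all $x$ in the shell $\{|g_1| \leq |x| \leq |g_1|+1\}$, whose volume is at least $C^{-1}e^{|g_1|}$. Using $|x| \leq |xgg_2^{-1}| + |g| + |g_2|$, we get
\[
e^{(1+\eps)|g_1|} I(g_1,g_2) \leq C\int_G e^{\eps|x|}I(x,g_2)~\dd x \leq Ce^{\eps|g_2|}\left(\int_G e^{\eps|g|}\varphi_\nu(g)~\dd g\right)^2.
\]
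The last integral is finite since $\eps < \nu-1$.
\end{proof}

\subsection{Magnetic flow near the critical energy}
\label{ssection:magnetic}

For $t > 0$, put
\[
\ell := \sinh t, \qquad Y_t := \ell^{-1}\Ad(a_{-t})V = X_\perp + (\coth t) V.
\]
Identify $G$ with the unit tangent bundle of $\D$. Up to a rotation in the fibers, $Y_t$ generates the magnetic flow at energy $\tfrac{1}{2}$ in a constant field of strength $\coth t$. The critical energy of this field is $\tfrac{1}{2}(1+\ell^{-2})$. The flow is $2\pi\ell$-periodic, and
\begin{equation}
\label{equation:orbit}
a_t\exp(sY_t) = R_{s/\ell}a_t
\end{equation}
projects to the circle of radius $t$ about $0$. As a matrix, $Y_t^2 = -(2\ell)^{-2}\mathbf{1}$. When $t \to \infty$, $Y_t$ converges to the nilpotent matrix $X_\perp+V$, which generates a horocyclic flow.

\subsubsection{Propagation estimate} The next lemma resembles the propagation estimate of \cite[\S2.2.3]{CL25}. It says that certain orbits of $Y_t$ move by a bounded amount during a time $\ell^{1/2}$, provided the motion may be shared between left and right translations.

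\begin{lemma}[Propagation estimate]
\label{lemma:propagation}
For every $C_0 > 0$ there exist $\delta > 0$ and $(C_n)_{n \geq 1}$ with the following property. Let $t \geq 1$ and $b \in G$, and suppose that $x := ba_t$ satisfies $|x| \geq |b|-C_0$. Then for $|s| \leq \delta\ell^{1/2}$,
\[
x\exp(sY_t) = b_1(s)\,x\,b_2(s),
\]
where $b_1,b_2$ are smooth paths in $\mathrm{SL}(2,\R)$ with $b_i(0) = \mathbf{1}$ and $\|\partial_s^n b_i(s)\| \leq C_n\ell^{-n/2}$ for all $n \geq 1$.
\end{lemma}

\begin{proof}
Write $x = R a_D R'$ with $R,R' \in K$ and $D = |x|$, and set
\[
Y := \Ad(R')Y_t = \begin{pmatrix} \alpha & \beta \\ \beta' & -\alpha \end{pmatrix}.
\]
Since $t \geq 1$, the entries of $Y$ are bounded. The matrix $\Ad(a_D)Y$ has upper right entry $e^D\beta$, and it has the same norm as $\Ad(x)Y_t = \ell^{-1}\Ad(b)V$. Therefore $|\beta| \leq C\ell^{-1}e^{|b|-D} \leq C\ell^{-1}$. The identity $Y^2 = -(2\ell)^{-2}\mathbf{1}$ reads $\alpha^2+\beta\beta' = -(2\ell)^{-2}$, so $|\alpha| \leq C\ell^{-1/2}$. Lastly, $t \leq |b|+D \leq 2D+C_0$. In summary,
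\begin{equation}
\label{equation:entries}
|\alpha| + |\beta| + e^{-D}|\beta'| \leq C\ell^{-1/2}.
\end{equation}

Put $S(s) := 2\ell\sin(s/2\ell)$ and $A(s) := \cos(s/2\ell)+\alpha S(s)$. By \eqref{equation:entries}, $1/2 \leq A(s) \leq 2$ for $|s| \leq \delta\ell^{1/2}$ if $\delta$ is small. As $\exp(sY) = \cos(s/2\ell)\mathbf{1} + S(s)Y$, Gaussian elimination gives
\[
a_D\exp(sY) = \begin{pmatrix} 1 & 0 \\ e^{-D}\beta' S/A & 1 \end{pmatrix} a_D \begin{pmatrix} A & \beta S \\ 0 & 1/A \end{pmatrix}.
\]
Let $b_1$ be the conjugate of the first matrix by $R$, and $b_2$ the conjugate of the last one by $R'^{-1}$. In the variable $\ell^{-1/2}s \in [-\delta,\delta]$, the functions $\ell^{-1/2}S$ and $\cos(s/2\ell)$ are bounded with all their derivatives, uniformly in $\ell$. The bounds on $b_1,b_2$ now follow from \eqref{equation:entries}.
\end{proof}

\subsubsection{Equidistribution and drift} For a function $F$ on $\D$, let $\langle F\rangle_t$ be its mean over the circle of hyperbolic radius $t$ about $0$. If $F$ is continuous and $\Gamma$-invariant, then
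\begin{equation}
\label{equation:equidistribution}
\langle F\rangle_t \to_{t \to \infty} \dfrac{1}{\vol(\Sigma)}\int_\Sigma F~\dd\!\vol.
\end{equation}
This is classical. Indeed, the closed orbit \eqref{equation:orbit} defines a probability measure on $\Gamma\backslash G$ which is invariant under the flow of $Y_t$. Any weak limit of these measures as $t \to \infty$ is invariant under the horocyclic flow. By Furstenberg's unique ergodicity theorem \cite{Fur73}, it is the Haar measure.

\begin{lemma}[Drift]
\label{lemma:drift}
Suppose that $\rho$ is non-elementary. Then $0 < \chi \leq \kappa$, and for all $w \in \D$,
\[
\liminf_{T \to \infty} T^{-1}\langle d(w,h(\bullet))\rangle_T \geq \chi.
\]
\end{lemma}

\begin{proof}
Let $b := \log\cosh d(w,\bullet)$. This function is smooth and $b \leq d(w,\bullet)$. Its Hessian has eigenvalues $1$ and $\cosh^{-2}d(w,\bullet)$, so at each point it is at least $\xi\otimes\xi$ for some unit covector $\xi$. Since $h$ is harmonic,
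\[
\operatorname{div}\nabla(b\circ h) = \operatorname{Tr}\big(\nabla^2b(dh,dh)\big) \geq |\xi\circ dh|^2 \geq \sigma^2.
\]
Integrating over the disc of radius $T$ yields
\[
\partial_T\langle b\circ h\rangle_T \geq \dfrac{1}{\sinh T}\int_0^T \langle\sigma^2\rangle_t\sinh t~\dd t.
\]
By \eqref{equation:equidistribution}, the right-hand side tends to $\chi$. This proves the lower bound on the drift.

Any two continuous equivariant maps are at bounded distance from each other. Hence $d(w,h(z)) \leq \kappa d(0,z)+C$, and $\chi \leq \kappa$. If $\chi = 0$, then $dh$ has rank at most one everywhere. By a theorem of Sampson \cite{Sam78}, such a harmonic map is constant or takes its values in a geodesic. Then $\rho(\Gamma)$ preserves a point or a geodesic, which is excluded.
\end{proof}

\subsection{Landau levels on the group}
\label{ssection:discrete}

For a holomorphic function $F$ and $g \in G$, write $(F|_kg)(w) := F(gw)g'(w)^k$. The Casimir operator acts on holomorphic $k$-differentials by the scalar $k(1-k)$. Hence, wherever it is defined,
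\begin{equation}
\label{equation:casimir}
g \mapsto (F|_kg)(w) \quad\text{is annihilated by}\quad \Box-k(1-k).
\end{equation}
Fix $k \geq 2$. For $z,w \in \D$, this applies to
\[
\mathbf{e}_{z,w}(g) := \dfrac{g'(w)^k}{(1-\con{z}\,g(w))^{2k}},
\]
which is antiholomorphic in $z$ and holomorphic in $w$. Direct computations give
\begin{gather}
\label{equation:modulus}
(1-|z|^2)^k(1-|w|^2)^k|\mathbf{e}_{z,w}(g)| = \cosh(d(z,gw)/2)^{-2k}, \\
\label{equation:covariance}
\mathbf{e}_{z,w}(g_1^{-1}gg_2) = \con{g_1'(z)}^k g_2'(w)^k~\mathbf{e}_{g_1z,g_2w}(g).
\end{gather}
In particular $|\mathbf{e}_{z,w}| \leq C\varphi_k$, locally uniformly in $(z,w)$.

The $\mathbf{e}_{z,w}$ are matrix coefficients of the holomorphic discrete series. The following facts are part of the Plancherel theorem and of the Schur orthogonality relations for $G$, see \cite{Bar47,Kna86}.

\begin{theorem}
\label{theorem:bargmann}
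The negative eigenvalues of $\Box$ on $L^2(G)$ are the numbers $k(1-k)$, $k \geq 2$. The eigenspace for $k(1-k)$ is the closed span of the functions $\mathbf{e}_{z,w}$ and of their complex conjugates. There is $A_k > 0$ such that
\begin{equation}
\label{equation:schur}
\langle\mathbf{e}_{z,w},\mathbf{e}_{z',w'}\rangle_{L^2(G)} = A_k(1-\con{z}z')^{-2k}(1-w\con{w'})^{-2k}.
\end{equation}
\end{theorem}

A function $U$ on $G$ has \emph{type} $(m,n) \in \Z^2$ if $U(R_\theta gR_{\theta'}) = e^{i(m\theta+n\theta')}U(g)$. For instance, $\mathbf{e}_{0,0}$ has type $(k,k)$. Suppose that $U \in L^1_{\mathrm{loc}}(G)$ has type $(m,n)$ and $\Box U = \nu(1-\nu)U$ with $\nu > 1$. Then $U$ is an eigenfunction of the elliptic operator $X^2+X_\perp^2+V^2$, so it is smooth. The function $y(t) := U(a_t)$ solves
\begin{equation}
\label{equation:radial}
y'' + (\coth t)y' - \dfrac{m^2+n^2-2mn\cosh t}{\sinh^2t}\,y = \nu(\nu-1)y.
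\end{equation}
This equation has regular singular points at $t = 0$ and at $e^{-t} = 0$. Its indicial roots show that:
\begin{enumerate}[label=(\alph*)]
\item if $m = n$, the solutions which are bounded near $t = 0$ form a line;
\item as $t \to \infty$, either $y = \mc{O}(e^{-\nu t})$, or $y \sim ce^{(\nu-1)t}$ with $c \neq 0$.
\end{enumerate}

\section{Construction of eigenfunctions}
\label{section:construction}

We build two families of eigenfunctions:
\begin{itemize}
\item in \S\ref{ssection:poincare}, Poincar\'e series, which span an infinite-dimensional dense subspace of $\mc{E}_k$;
\item in \S\ref{ssection:analytic}, real-analytic eigenfunctions attached to a holomorphic equivariant map.
\end{itemize}

\subsection{Poincar\'e series}
\label{ssection:poincare}

Let $\nu > 1$. By unfolding, Lemma \ref{lemma:convolution} and \eqref{equation:gamma},
\begin{equation}
\label{equation:l2}
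\int_M\Big(\sum_{\gamma\in\Gamma}\varphi_\nu(\gamma\cdot g)\Big)^2\dd g = \sum_{\gamma\in\Gamma}I(\gamma,\rho(\gamma)) \leq C\sum_{\gamma\in\Gamma}e^{-(1+\eps(1-\kappa))|\gamma|} < \infty.
\end{equation}
Unfolding again and applying the Cauchy--Schwarz inequality, we obtain
\begin{equation}
\label{equation:integrable}
\int_G|u|\varphi_\nu~\dd g < \infty, \qquad \forall u \in L^2(M).
\end{equation}

Fix $k \geq 2$. By \eqref{equation:l2}, the series
\[
P_{z,w}(g) := \sum_{\gamma\in\Gamma}\mathbf{e}_{z,w}(\gamma^{-1}g\rho(\gamma))
\]
converges in $L^2_{\mathrm{loc}}(G)$, and its sum belongs to $\mc{E}_k$. For $u \in \mc{E}_k$, we define
\[
\Phi_u(z,w) := \int_G u\,\mathbf{e}_{z,w}~\dd g = \int_M uP_{z,w}~\dd g.
\]
This function is antiholomorphic in $z$ and holomorphic in $w$. By \eqref{equation:covariance},
\begin{equation}
\label{equation:automorphy}
\Phi_u(\gamma z,\rho(\gamma)w)~\con{\gamma'(z)}^k\rho(\gamma)'(w)^k = \Phi_u(z,w), \qquad \forall\gamma\in\Gamma.
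\end{equation}

\begin{proposition}
\label{proposition:complete}
Every negative eigenvalue of $\Box$ on $L^2(M)$ has the form $k(1-k)$ with $k \geq 2$ an integer. If $u \in \mc{E}_k$ and $\Phi_u = \Phi_{\con{u}} = 0$, then $u = 0$. In other words, the $P_{z,w}$ and their conjugates span a dense subspace of $\mc{E}_k$.
\end{proposition}

\begin{proof}
Let $u \in L^2(M)$ satisfy $\Box u = \nu(1-\nu)u$ with $\nu > 1$. Let $u_{m,n}$ be its component of type $(m,n)$ on $G$, obtained by averaging over $K\times K$ against a character. It solves the same equation. By \eqref{equation:integrable},
\[
\int_0^\infty|u_{m,n}(a_t)|e^{-\nu t}\sinh t~\dd t < \infty.
\]
This rules out the second alternative in (b). Hence $u_{m,n} = \mc{O}(\varphi_\nu)$, and $u_{m,n} \in L^2(G)$. If $u \neq 0$, some $u_{m,n}$ is non-zero, and $\nu$ is an integer by Theorem \ref{theorem:bargmann}.

Assume now that $\nu = k$ and $\Phi_u = \Phi_{\con{u}} = 0$. By \eqref{equation:covariance}, $K\times K$ permutes the $\mathbf{e}_{z,w}$ up to phases. So $u_{m,n}$ is orthogonal in $L^2(G)$ to all the $\mathbf{e}_{z,w}$ and to their conjugates. By Theorem \ref{theorem:bargmann} again, $u_{m,n} = 0$ for all $m,n$, and $u = 0$.
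\end{proof}

\begin{proposition}
\label{proposition:infinite}
For every $k \geq 2$, the span of the $P_{z,w}$ has infinite dimension.
\end{proposition}

\begin{proof}
Unfolding, and using \eqref{equation:covariance} and \eqref{equation:schur}, we find
\begin{equation}
\label{equation:gram}
\langle P_{z,w},P_{z',w'}\rangle_{L^2(M)} = A_k\sum_{\gamma\in\Gamma}\con{\mathbf{e}_{z',z}(\gamma)}~\mathbf{e}_{w',w}(\rho(\gamma)).
\end{equation}
Note that $\sum_\gamma|\mathbf{e}_{z',z}(\gamma)|$ converges locally uniformly, by \eqref{equation:gamma}.

For a subgroup $N \subset \Gamma$, put $\Theta_N(z',z) := \sum_{\gamma\in N}\mathbf{e}_{z',z}(\gamma)$. Up to a constant, $\Theta_\Gamma$ is the reproducing kernel of the space of holomorphic $k$-differentials on $\Sigma$, see \cite[Chapter III]{Kra72}. This space is non-zero by the Riemann--Roch theorem, so $\Theta_\Gamma \neq 0$. Since
\[
\Theta_\Gamma(z',z) = \sum_{\gamma\in N\backslash\Gamma}\Theta_N(z',\gamma z)\gamma'(z)^k,
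\]
also $\Theta_N \neq 0$. Being antiholomorphic in $z'$ and holomorphic in $z$, $\Theta_N$ cannot vanish identically on the diagonal. We take $N := \ker\rho$ and fix $z$ with $\Theta_N(z,z) \neq 0$.

Choose a point $\omega \in \partial\D$ which is fixed by no non-trivial element of the countable group $\rho(\Gamma)$. Set $v_w := (1-|w|^2)^kP_{z,w}$ and let $w \to \omega$. Then $d(w,\rho(\gamma)w) \to \infty$ for all $\gamma \notin N$, and $d(w',\rho(\gamma)w) \to \infty$ for all $\gamma$ and all fixed $w'$. By \eqref{equation:modulus} and dominated convergence in \eqref{equation:gram},
\[
\|v_w\|^2_{L^2(M)} \to A_k\con{\Theta_N(z,z)} \neq 0, \qquad \langle v_w,P_{z',w'}\rangle_{L^2(M)} \to 0 \quad \forall z',w' \in \D.
\]
These two limits are incompatible if the $P_{z',w'}$ span a space of finite dimension.
\end{proof}

\subsection{Analytic eigenfunctions}
\label{ssection:analytic}

The formula below is suggested by the Atiyah--Bott formula \cite{AB68} for the trace of a holomorphic contraction acting on $k$-differentials.

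\begin{proposition}
\label{proposition:analytic}
If there is a non-constant holomorphic equivariant map $f : \D \to \D$, then each $\mc{E}_k$ contains a non-zero real-analytic function.
\end{proposition}

\begin{proof}
By \eqref{equation:gamma}, $f \notin G$. The Schwarz--Pick lemma and the compactness of $\Sigma$ then give $\sup\|df\| < 1$. Thus, for each $g \in G$, the map $g\circ f$ has a unique fixed point $x(g) \in \D$, with multiplier $\mu(g) := (g\circ f)'(x(g))$ of modulus $< 1$. Both depend real-analytically on $g$, by the implicit function theorem. Since $(\gamma\cdot g)\circ f = \gamma\circ(g\circ f)\circ\gamma^{-1}$, the function $\mu$ descends to $M$. It is not identically zero, because every point of $\D$ is of the form $x(g)$. Set
\[
u(g) := \dfrac{\mu(g)^k}{1-\mu(g)} = \dfrac{1}{2\pi i}\oint\dfrac{g'(f(z))^k}{z-g(f(z))}f'(z)^k~\dd z.
\]
For $g$ near a given $g_0$, the integral may be taken over a fixed small circle around $x(g_0)$. For each $z$ on this circle, the integrand is a function of $g$ of the form \eqref{equation:casimir}. Hence $u \in \mc{E}_k$.
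\end{proof}

\section{Holomorphic differentials of regular eigenfunctions}
\label{section:differentials}

Fix $k \geq 2$ and a compact set $\mc{F} \subset \D$ with $\Gamma\mc{F} = \D$. We study $\Phi_u$ for $u \in \mc{E}_k\cap C^r(M)$ in two steps:
\begin{itemize}
\item in \S\ref{ssection:averaging}, the propagation estimate gives regularity of $\Phi_u$ up to the boundary;
\item in \S\ref{ssection:rigidity}, the drift estimate shows that $\Phi_u$ is rational in $w$.
\end{itemize}

\subsection{Averaging over closed magnetic orbits}
\label{ssection:averaging}

We first replace $\mathbf{e}_{0,0}$ by a compactly supported test function.

\begin{lemma}
\label{lemma:local}
There is $\psi \in C^\infty_{\mathrm{c}}(G)$ such that for all $u \in \mc{E}_k$ and $g_1,g_2 \in G$:
\[
\int_G u(g_1gg_2^{-1})\psi(g)~\dd g = \con{g_1'(0)}^kg_2'(0)^k~\Phi_u(g_10,g_20).
\]
\end{lemma}

\begin{proof}
By \eqref{equation:covariance}, the identity holds with $\mathbf{e}_{0,0}$ in place of $\psi$. Take $\psi := \vartheta\mathbf{e}_{0,0}$, where $\vartheta \in C^\infty_{\mathrm{c}}(G)$ is bi-$K$-invariant and $\int_G(1-\vartheta)|\mathbf{e}_{0,0}|^2 = 0$. Let $U(g) := u(g_1gg_2^{-1})$. As $(1-\vartheta)\mathbf{e}_{0,0}$ has type $(k,k)$, the integral $\int_GU(1-\vartheta)\mathbf{e}_{0,0}$ only involves the component of $U$ of type $(-k,-k)$. By (a), this component is a multiple of $\con{\mathbf{e}_{0,0}}$. So the integral vanishes.
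\end{proof}

\begin{proposition}
\label{proposition:boundary}
Let $r \geq 1$ and $u \in \mc{E}_k\cap C^r(M)$. Write $\Phi_u(z,w) = \sum_{m\geq0}c_m(z)w^m$. Then there is $C > 0$ such that for all $z \in \mc{F}$ and $m \geq 0$:
\[
|c_m(z)| \leq C(m+1)^{k-r/2}\log(m+3).
\]
\end{proposition}

\begin{proof}
Choose $g_1 \in G$ with $g_10 = z$. Then $|g_1|$ is bounded, and the constants below do not depend on $z \in \mc{F}$. For $t \geq 1$ and $\tau := \tanh(t/2)$, Lemma \ref{lemma:local} gives
\begin{equation}
\label{equation:fourier}
F_t(\theta) := \int_Gu\big(g_1g(R_\theta a_t)^{-1}\big)\psi(g)~\dd g = \con{g_1'(0)}^k(1-\tau^2)^k\sum_{m\geq0}c_m(z)\tau^me^{i(m+k)\theta}.
\end{equation}
Moving all derivatives onto $\psi$ would only give $\partial_\theta^rF_t = \mc{O}(\ell^r)$, where $\ell = \sinh t$. We claim that
\begin{equation}
\label{equation:gain}
|\partial_\theta^rF_t(\theta)| \leq Ct\,\ell^{r/2}.
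\end{equation}

Choose $\eta \in C^\infty_{\mathrm{c}}(G)$ with $\sum_\gamma\eta(\gamma\cdot g) = 1$ for all $g$, and set $v := \eta u \in C^r_{\mathrm{c}}(G)$. Fix $\theta$, and put
\[
y_\gamma := \gamma^{-1}g_1, \qquad x_\gamma := \rho(\gamma)^{-1}R_\theta a_t.
\]
By \eqref{equation:orbit}, $F_t(\theta+s/\ell) = \sum_\gamma J_\gamma(s)$, where
\[
J_\gamma(s) := \int_Gv\big(y_\gamma g(x_\gamma\exp(sY_t))^{-1}\big)\psi(g)~\dd g.
\]
For fixed $t$, only finitely many terms are non-zero. Moreover $J_\gamma$ vanishes near $s = 0$ unless the set
\[
\Omega_\gamma := \{g \in \supp\psi ~|~ y_\gamma gx_\gamma^{-1} \in \supp\eta\}
\]
is non-empty.

Consider such a $\gamma$. Then $|y_\gamma|-|x_\gamma|$ is bounded, hence so is $|\gamma|-|x_\gamma|$. Together with \eqref{equation:gamma}, this has three consequences. First, $|\gamma| \leq \kappa|\gamma|+t+C$, so that $|\gamma| \leq Ct$. Second, Lemma \ref{lemma:convolution} gives
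\[
\vol(\Omega_\gamma) \leq CI(y_\gamma,x_\gamma) \leq Ce^{-|\gamma|}.
\]
Third, $|x_\gamma| \geq |\rho(\gamma)|-C_0$ for a uniform constant $C_0$. We may thus apply Lemma \ref{lemma:propagation} with $b = \rho(\gamma)^{-1}R_\theta$. After the change of variables $g \mapsto gb_2(s)$, it yields
\[
J_\gamma(s) = \int_Gv\big(y_\gamma gx_\gamma^{-1}b_1(s)^{-1}\big)\psi(gb_2(s))~\dd g.
\]
Both $v$ and $\psi$ are now translated on the right, by paths whose $n$-th derivatives are $\mc{O}(\ell^{-n/2})$. Therefore
\[
|\partial_s^rJ_\gamma(0)| \leq C\ell^{-r/2}\|v\|_{C^r}\|\psi\|_{C^r}\vol(\Omega_\gamma) \leq C\ell^{-r/2}e^{-|\gamma|}.
\]
By \eqref{equation:gamma}, the sum of $e^{-|\gamma|}$ over $|\gamma| \leq Ct$ is $\mc{O}(t)$. Since $\partial_\theta = \ell\partial_s$, this proves \eqref{equation:gain}.

Taking the Fourier coefficient of index $m+k$ in \eqref{equation:fourier}, we obtain
\[
(m+k)^r(1-\tau^2)^k\tau^m|c_m(z)| \leq Ct\,\ell^{r/2}.
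\]
It remains to choose $t = \log(m+3)$. Then $\ell \leq m+3$ and $\tau = (m+2)/(m+4)$, so that $\tau^m \geq e^{-2}$ and $1-\tau^2 \geq 2/(m+4)$.
\end{proof}

\subsection{Rankin--Cohen brackets}
\label{ssection:rigidity}

For a holomorphic function $F$ on $\D$ and $n \geq 0$, let
\[
[F]_n := \sum_{i+j=n}\dfrac{(-1)^iF^{(i)}F^{(j)}}{i!\,j!\,(i+2k-1)!\,(j+2k-1)!}.
\]
Up to a constant, this is the $n$-th Rankin--Cohen bracket of $F$ with itself in weight $2k$. By \cite[Theorem 7.1]{Coh75} (see also \cite{Zag94}),
\begin{equation}
\label{equation:cohen}
[F|_kg]_n = [F]_n|_{2k+n}\,g, \qquad \forall g \in G.
\end{equation}

For the rest of this section, $\rho$ is non-elementary, and we set
\begin{equation}
\label{equation:p}
p := \lfloor 2k/\chi\rfloor+1-2k, \qquad r_0 := 2k+2p+3.
\end{equation}
Then $(2k+p)\chi > 2k$, and $p \geq 1$ because $\chi < 1$. If $u \in \mc{E}_k\cap C^{r_0}(M)$, Proposition \ref{proposition:boundary} shows that $\sum_m(m+1)^p|c_m(z)|$ is bounded on $\mc{F}$. So the derivatives of $\Phi_u$ in $w$ of order at most $p$ are bounded on $\mc{F}\times\D$. By the Cauchy inequalities, for all $j \geq 0$:
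\begin{equation}
\label{equation:cauchy}
|\partial_w^j\Phi_u(z,w)| \leq C_j(1-|w|)^{-\max(j-p,0)}, \qquad \forall z \in \mc{F},\; w \in \D.
\end{equation}

\begin{lemma}
\label{lemma:vanishing}
Let $u \in \mc{E}_k\cap C^{r_0}(M)$. Then $[\Phi_u(z,\bullet)]_n = 0$ for all $z \in \D$ and $n \geq p$.
\end{lemma}

\begin{proof}
Let $\Psi(z,w) := [\Phi_u(z,\bullet)]_n(w)$. If $i+j = n \geq p$, then $\max(i-p,0)+\max(j-p,0) \leq n-p$. So \eqref{equation:cauchy} gives $|\Psi(z,w)| \leq C(1-|w|)^{p-n}$ for $z \in \mc{F}$. For such $z$, $1-|w|$ is comparable to $e^{-d(w,h(z))}$. Hence
\begin{equation}
\label{equation:decay}
(1-|z|^2)^{2k}(1-|w|^2)^{2k+n}|\Psi(z,w)| \leq Ce^{-(2k+p)d(w,h(z))}.
\end{equation}
By \eqref{equation:automorphy} and \eqref{equation:cohen}, both sides are invariant under $(z,w) \mapsto (\gamma z,\rho(\gamma)w)$. Thus \eqref{equation:decay} holds on all of $\D\times\D$.

Fix $w$, take logarithms in \eqref{equation:decay}, and average in $z$ over the circle of radius $T$. By Lemma \ref{lemma:drift},
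\[
\langle\log|\Psi(\bullet,w)|\rangle_T \leq \big(2k-(2k+p)\chi+o(1)\big)T \to_{T\to\infty} -\infty.
\]
But $\Psi(\bullet,w)$ is antiholomorphic. If it were not identically zero, the left-hand side would be finite and non-decreasing in $T$, by Jensen's formula.
\end{proof}

\begin{proposition}
\label{proposition:rigidity}
Let $u \in \mc{E}_k\cap C^{r_0}(M)$ with $\Phi_u \neq 0$. Then $h$ is holomorphic. Moreover, for all $z \in \D$,
\[
w \mapsto (1-\con{h(z)}w)^{2k+p}\,\Phi_u(z,w)
\]
is a polynomial of degree at most $p$.
\end{proposition}

\begin{proof}
Consider the Cohen--Kuznetsov series
\[
\mc{C}(z,y) := \sum_{m\geq0}\dfrac{c_m(z)}{(m+2k-1)!}\,y^m, \qquad y \in \C.
\]
By \eqref{equation:cauchy} and \eqref{equation:automorphy}, $\Phi_u(z,\bullet)$ is bounded on $\D$ for every $z \in \D$. So the sequence $(c_m(z))_{m \geq 0}$ is bounded, and $\mc{C}(z,\bullet)$ is entire of exponential type. By definition of the brackets,
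\[
\mc{C}(z,-y)\,\mc{C}(z,y) = \sum_{n\geq0}[\Phi_u(z,\bullet)]_n(0)~y^n.
\]
By Lemma \ref{lemma:vanishing}, this is a polynomial in $y$ of degree less than $p$.

Let $\D'$ be the non-empty $\Gamma$-invariant set of those $z$ for which $\Phi_u(z,\bullet) \neq 0$. For $z \in \D'$, the function $\mc{C}(z,\bullet)$ has fewer than $p$ zeros, counted with multiplicity. By Hadamard's factorization theorem,
\[
\mc{C}(z,y) = Q_z(y)e^{\zeta(z)y}, \qquad Q_z(y) = \sum_{j<p}q_j(z)y^j \neq 0,
\]
for some $\zeta(z) \in \C$. Comparing Taylor coefficients and summing the binomial series, we get
\begin{equation}
\label{equation:rational}
\Phi_u(z,w) = \sum_{j<p}(j+2k-1)!~q_j(z)\dfrac{w^j}{(1-\zeta(z)w)^{2k+j}}.
\end{equation}
Thus $\Phi_u(z,w)\dd w^k$ extends to a meromorphic $k$-differential on the Riemann sphere with exactly one pole, located at $1/\zeta(z)$. (If $\zeta(z) = 0$, the pole is at $\infty$. Otherwise \eqref{equation:rational} is $\mc{O}(w^{-2k})$ at $\infty$, so the differential is regular there.) As $\Phi_u(z,\bullet)$ is bounded on $\D$, we have $|\zeta(z)| < 1$. By \eqref{equation:automorphy}, $\rho(\gamma)$ maps the pole $1/\zeta(z)$ to the pole $1/\zeta(\gamma z)$. Since the reflection $w \mapsto 1/\con{w}$ commutes with $G$, the map $\con{\zeta} : \D' \to \D$ is equivariant.

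We now examine its dependence on $z$. Let $n$ be the maximal degree of $Q_z$ for $z \in \D'$. Let $W(z,y)$ be the Wronskian in $y$ of $\mc{C},\partial_y\mc{C},\dots,\partial_y^n\mc{C}$. For $z \in \D'$, these $n+1$ functions are annihilated by $(\partial_y-\zeta(z))^{n+1}$, so Abel's identity gives
\[
\partial_yW(z,0) = (n+1)\zeta(z)W(z,0).
\]
They are linearly independent when $\deg Q_z = n$, and then $W(z,0) \neq 0$. Both $W(z,0)$ and $\partial_yW(z,0)$ are polynomials in the $c_m(z)$, hence antiholomorphic in $z$. Therefore $\con{\zeta}$ is defined and holomorphic outside the discrete set $\{W(\bullet,0) = 0\}$. Being bounded, it extends from there to a holomorphic map on $\D$. The extension takes its values in $\D$ by the maximum principle, and it is equivariant by continuity.

A holomorphic map is harmonic, so the extension equals $h$ by uniqueness. The last assertion follows from \eqref{equation:rational} outside a discrete set of $z$, and then for all $z$ by continuity.
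\end{proof}

\section{Proof of the main results}
\label{section:proofs}

It remains to assemble the results of \S\ref{section:construction} and \S\ref{section:differentials}.

\subsection{Proof of Theorem \ref{theorem:spectrum}} Only the regularity of the Poincar\'e series is still missing.

\begin{proof}[Proof of Theorem \ref{theorem:spectrum}]
(i) Combine Propositions \ref{proposition:complete} and \ref{proposition:infinite}.

(ii) By Proposition \ref{proposition:complete}, it is enough to show that $P_{z,w} \in C^r(M)$. By \eqref{equation:covariance}, any derivative of $\mathbf{e}_{z,w}$ along left-invariant vector fields is a linear combination of the $\partial_w^j\mathbf{e}_{z,w}$. By the Cauchy inequalities, it is $\mc{O}(\varphi_k)$. Applying a left-invariant field $Z$ to $g \mapsto \mathbf{e}_{z,w}(\gamma^{-1}g\rho(\gamma))$ amounts to applying $\Ad(\rho(\gamma)^{-1})Z$ to $\mathbf{e}_{z,w}$. For $g$ in a compact set, $|\gamma^{-1}g\rho(\gamma)| \geq (1-\kappa)|\gamma|-C$. So the $C^r$ norm of this term on the compact set is at most
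\[
Ce^{(\kappa r-k(1-\kappa))|\gamma|}.
\]
By \eqref{equation:gamma}, this is summable over $\Gamma$ when $\kappa r < k(1-\kappa)-1$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:smooth}} The integer $r_0$ of \eqref{equation:p} satisfies
\[
r_0 = 2\lfloor2k/\chi\rfloor-2k+5 \leq 4k/\chi+1,
\]
because $k \geq 2$. Hence Proposition \ref{proposition:rigidity} applies to all $u \in \mc{E}_k\cap C^r(M)$. Note that this space is stable under complex conjugation.

\begin{proof}[Proof of Theorem \ref{theorem:smooth}]
(i) Let $u \in \mc{E}_k\cap C^r(M)$. As $h$ is not holomorphic, Proposition \ref{proposition:rigidity} gives $\Phi_u = \Phi_{\con{u}} = 0$. By Proposition \ref{proposition:complete}, $u = 0$.

(ii) The map $h$ is not constant since $\chi > 0$, so Proposition \ref{proposition:analytic} provides a non-zero real-analytic element of $\mc{E}_k$. On the space $\mc{V} := \{\Phi_u ~|~ u \in \mc{E}_k\cap C^r(M)\}$, consider
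\[
\|\Phi\| := \sup_{z,w\in\D}(1-|z|^2)^k(1-|w|^2)^k|\Phi(z,w)|.
\]
By \eqref{equation:automorphy}, the supremum may be restricted to $z \in \mc{F}$. On $\mc{F}\times\D$, the factor $|1-\con{h(z)}w|$ is bounded above and below by positive constants. All norms on polynomials of degree at most $p$ are equivalent. So Proposition \ref{proposition:rigidity} yields $C > 0$ such that
\begin{equation}
\label{equation:compact}
\|\Phi\| \leq C\sup\{|\Phi(z,w)| ~:~ z \in \mc{F},\; |w| \leq 1/2\}, \qquad \forall\Phi \in \mc{V}.
\end{equation}
The elements of $\mc{V}$ are holomorphic in $(\con{z},w)$. By Montel's theorem, any sequence in the unit ball of $(\mc{V},\|\bullet\|)$ has a subsequence converging locally uniformly on $\D\times\D$. By \eqref{equation:compact}, this subsequence is Cauchy for $\|\bullet\|$. The unit ball is thus totally bounded, and $\mc{V}$ has finite dimension by Riesz's theorem. By Proposition \ref{proposition:complete}, the $\R$-linear map $u \mapsto (\Phi_u,\Phi_{\con{u}})$ embeds $\mc{E}_k\cap C^r(M)$ in $\mc{V}\times\mc{V}$. This proves (ii).

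In both cases, $\mc{E}_k\cap C^\infty(M)$ has finite dimension. It cannot be dense in $\mc{E}_k$, which has infinite dimension by Theorem \ref{theorem:spectrum}.
\end{proof}

\subsection{Proof of Corollary \ref{corollary:deformation}} We end with the construction of examples.

\begin{proof}[Proof of Corollary \ref{corollary:deformation}]
Let $\rho$ be admissible and non-elementary. If the non-constant map $h$ were holomorphic, its Jacobian would be positive outside a discrete set, and we would have $e(\rho) > 0$. The first claim thus follows from Theorem \ref{theorem:spectrum}(i) and Theorem \ref{theorem:smooth}(i).

The group $\Gamma$ surjects onto a free group of rank two. Define $\rho_\eps$ by sending the two generators to $a_\eps$ and $R_{\pi/2}a_\eps R_{-\pi/2}$. For $\eps > 0$, these are hyperbolic elements without a common fixed point, so $\rho_\eps$ is non-elementary. As $\eps \to 0$, $\rho_\eps$ tends to the trivial representation, which is admissible and has Euler number $0$. Admissibility is an open condition \cite{Kas09,GK17}, and the Euler number is locally constant. Hence, for small $\eps > 0$, $\rho_\eps$ is admissible and $e(\rho_\eps) = 0$.
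\end{proof}

\end{document}
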